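\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2cm,right=2cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\bi}{\mathbf i}
\newcommand{\ve}{\varepsilon}
\newcommand{\ka}{\kappa}
\DeclareMathOperator{\sgn}{sign}
\DeclareMathOperator{\ad}{ad}
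\DeclareMathOperator{\tr}{tr}

\title{The Thomas--Fermi theory of graphene as a limit of\\ many--body quantum mechanics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the Thomas--Fermi energy of graphene,
$$\mathcal E^{TF}_V(\rho)=\frac23\int_{\R^2}|\rho|^{\frac32}dx-\int_{\R^2}V\rho\,dx+\frac1{4\pi}\iint_{\R^2\times\R^2}\frac{\rho(x)\rho(y)}{|x-y|}dxdy,$$
in which $\rho$ may change sign, from the many--body Hamiltonian of electrons on the half--filled honeycomb lattice with unscreened Coulomb repulsion. As the coupling constant $g$ tends to zero, the energy shift and the charge density produced by an external potential converge, after rescaling, to the Thomas--Fermi minimum and minimizer. The lengths in the problem may grow like any power of $1/g$, and no mean--field or no--pair approximation is assumed. In particular, the logarithmic screening law for a point charge holds for the true ground states in this limit. We also give an error bound per unit area which survives the thermodynamic limit. It implies that the charge gap of the infinite sheet is smaller than every power of $g$. The proof rests on a multiscale unitary transformation which removes the interacting Dirac sea.
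\end{abstract}

\tableofcontents

\section{Introduction}

This paper is concerned with the quantum mechanical origin of the energy
\begin{equation}\label{TF}
\mathcal E^{TF}_V(\rho)=\frac23\int_{\R^2}|\rho|^{\frac32}dx-\int_{\R^2}V\rho\,dx+\frac12\|\rho\|^2_{\mathring H^{-1/2}(\R^2)},\qquad \rho\in\mathcal H:=L^{\frac32}(\R^2)\cap\mathring H^{-\frac12}(\R^2).
\end{equation}
For regular $\rho$ the last term equals $\frac1{4\pi}\iint\rho(x)\rho(y)|x-y|^{-1}dxdy$. The function $\rho$ is the density of electrons minus the density of holes that a potential $V$ induces in a graphene sheet.

The model goes back to DiVincenzo and Mele \cite{DM} and Katsnelson \cite{Kat}. Its mathematical theory is due to Moroz and Muratov \cite{MM}, and Greco \cite{Greco} extended that theory to Riesz kernels and general powers. We shall use two facts from these works.
\begin{itemize}
\item[$(a)$] For every $V\in L^3(\R^2)$ the energy \eqref{TF} has a unique minimizer $\rho_V\in\mathcal H$ (\cite{MM}, \cite[Theorem 1.1]{Greco}).
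\item[$(b)$] If $V(x)=\frac z{2\pi}(1+|x|^2)^{-1/2}$ with $z>0$, then $\rho_V>0$, $\int\rho_V=z$, and $\rho_V(x)\simeq|x|^{-2}(\log|x|)^{-2}$ as $|x|\to\infty$ (\cite{MM}, \cite[Theorem 1.5 and Corollary 6.2]{Greco}).
\end{itemize}
Statement $(b)$ says that an external charge is screened completely, but only at a logarithmic rate. Other approximations and other regimes lead to different answers, see \cite{FNS,HLS,SKL} and the discussion in \cite{LMM}. It is therefore natural to ask whether \eqref{TF} describes interacting electrons at all. For atoms and molecules the corresponding question was settled by Lieb and Simon \cite{LS}; see also \cite{Lieb}, as well as \cite{NPS} for two--dimensional atoms and \cite{FLS} for general mean--field systems. To our knowledge there is no such result for graphene. Three features separate the problem from the classical ones.
\begin{itemize}
\item The electrons fill a Dirac sea, and \eqref{TF} is a difference of two large energies. In the regime considered below, the correlation energy of the sea suggested by second order perturbation theory can exceed this difference by any power of the inverse coupling constant. Comparing each energy with its Hartree--Fock value is then of no use.
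\item The one--particle operator has no spectral gap, and the Coulomb energy scales like the kinetic energy. All scales between the lattice spacing and the Fermi wavelength contribute.
\item The interaction is not summable.
\end{itemize}
For weak short range interactions the half--filled ground state was constructed by Giuliani and Mastropietro \cite{GM}. For long range interactions the rigorous results we know of hold either order by order in renormalized perturbation theory \cite{GMP} or in the Hartree--Fock approximation \cite{HLS}.

We now describe the quantum model. Let $\cL$ be the lattice generated by $(\frac32,\pm\frac{\sqrt3}2)$. For an integer $R\ge4$ not divisible by $3$ we set
$$\T=\R^2/R\cL,\qquad \Lambda=\big(\cL\cup(\cL+(1,0))\big)/R\cL .$$
Thus $\Lambda$ is a periodic honeycomb lattice with bonds of length one and area $\mathsf A=3\sqrt3/4$ per site. The condition on $R$ excludes zero modes. The hopping operator $h$ on $\ell^2(\Lambda)$ is $-\frac23$ times the adjacency matrix, so that the Fermi velocity is one. The periodic Coulomb potential of a unit charge at height $a\ge0$ above the sheet is
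\begin{equation}\label{wa}
w_a(x)=\frac{2\pi}{|\T|}\sum_{p\in (R\cL)^*\setminus\{0\}}\frac{e^{-a|p|}}{|p|}\,e^{ip\cdot x}.
\end{equation}
For $1\le a\le R$ it equals $(a^2+|x|^2)^{-1/2}+O(1/R)$. Let $\psi_{x\sigma}$, with $x\in\Lambda$ and $\sigma\in\{\uparrow,\downarrow\}$, be the annihilation operators on the fermionic Fock space. For an operator $T$ on $\ell^2(\Lambda)$ and a real function $f$ we write
$$Q(T)=\frac12\sum_{x,y,\sigma}T(x,y)[\psi^*_{x\sigma},\psi_{y\sigma}],\qquad q_x=\sum_\sigma\psi^*_{x\sigma}\psi_{x\sigma}-1,\qquad q(f)=\sum_xf(x)q_x=Q(f).$$
The kinetic energy $H_0$ is $Q(h)$ minus its lowest eigenvalue. The Hamiltonian with coupling constant $g>0$, and its ground state energy in a potential $\Phi$, are
\begin{equation}\label{Ham}
H=H_0+\frac g2\sum_{x,y\in\Lambda}w_1(x-y)\,q_xq_y,\qquad E(\Phi)=\min\operatorname{spec}\big(H-q(\Phi)\big).
\end{equation}
As in \eqref{TF}, the total charge is not constrained.

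If $\Phi$ varies on a length $L$, the three terms of the energy balance when the Fermi momentum and the induced charge are of the order of
$$k_F:=\frac1{2gL}\qquad\text{and}\qquad Z:=\frac1{4\pi g^2}$$
(the role of the parameter $Zg^2$ is known from \cite{FNS}). We let $g\to0$, with $L$ and $R$ depending on $g$ in such a way that
\begin{equation}\label{regime}
gL\to\infty,\qquad R/L\to\infty,\qquad R\le g^{-N}\quad\text{for some fixed }N\in\N .
\end{equation}
The first condition places the Fermi level in the conical part of the band. Functions on $\T/L$ are identified with functions on its hexagonal cell centred at the origin, extended by zero. Our main result is the following.

\begin{theorem}\label{main}
Assume \eqref{regime}. Let $\Phi(x)=k_FV_g(x/L)$, where $V_g\in C^1(\T/L)$ satisfies, with $C$ independent of $g$,
$$|V_g(x)|\le C,\qquad|\nabla V_g(x)|\le C(1+|x|)^{-2},\qquad V_g\to V\ \text{ in }L^3(\R^2).$$
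Then the following statements hold:
\begin{itemize}
\item[$(i)$] $\displaystyle\lim_{g\to0}\frac{E(\Phi)-E(0)}{k_FZ}=\min_{\mathcal H}\mathcal E^{TF}_V$;
\item[$(ii)$] for any normalized ground states $\Psi_g$ of $H-q(\Phi)$ and every $f\in C^1_c(\R^2)$,
$$\lim_{g\to0}\frac1Z\sum_{x\in\Lambda}f\Big(\frac xL\Big)\langle\Psi_g,q_x\Psi_g\rangle=\int_{\R^2}f\rho_V\,dx .$$
\end{itemize}
\end{theorem}

No sign condition is imposed on $V$. For a point charge, Theorem \ref{main} turns $(b)$ into a statement about the many--body ground states.

\begin{corollary}\label{screening}
Assume \eqref{regime}, let $z>0$, and let $\Phi=gzZw_L$ be the potential of a charge $zZ$ at height $L$. Fix $f\in C_c^1(\R^2)$ with $0\le f\le1$ and $f=1$ near the origin. Then the unscreened fraction of the charge,
$$\mathcal Q(r):=1-\lim_{g\to0}\frac1{zZ}\sum_{x\in\Lambda}f\Big(\frac x{rL}\Big)\langle\Psi_g,q_x\Psi_g\rangle ,$$
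exists for every $r>0$, and $\mathcal Q(r)\simeq1/\log r$ as $r\to\infty$.
\end{corollary}

Theorem \ref{main} follows from an estimate in which the size of the sample is arbitrary. In lattice units the Thomas--Fermi energy of $\rho\in L^{3/2}(\T)$ is
\begin{equation}\label{FPhi}
\cF_\Phi(\rho)=\frac{2\sqrt\pi}3\int_\T|\rho|^{\frac32}-\int_\T\Phi\rho+\frac g2D_0(\rho),\qquad D_a(\rho):=\iint_{\T\times\T}w_a(x-y)\rho(x)\rho(y)\,dxdy .
\end{equation}
We measure the oscillation of $\Phi$ by $G(\Phi):=\sum_{x\in\Lambda}\sup_{|y-x|\le1}|\nabla\Phi(y)|^{3/2}$.

\begin{theorem}\label{uniform}
For every $\ve>0$ and $N\in\N$ there exist $g_0,C>0$ such that, for all $0<g\le g_0$, all $R$, and all $\Phi\in C^1(\T)$ with $\|\Phi\|_\infty\le g_0$,
$$\big|E(\Phi)-E(0)-\min\cF_\Phi\big|\le\ve\int_\T|\Phi|^3+g^{-1}G(\Phi)+CR^{-1}+g^NR^2 .$$
\end{theorem}

After dividing by $|\T|$ one may let $R\to\infty$ at fixed $g$. Theorem \ref{uniform} thus covers periodic or disordered potentials on the infinite sheet. Constant potentials give the equation of state.

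\begin{corollary}\label{gap}
For every $\ve>0$ and $N\in\N$ there exists $g_0>0$ with the following property. If $0<g\le g_0$ and $g^N\le|\mu|\le g_0$, then for all large $R$ every normalized ground state $\Psi$ of $H-\mu q(1)$ satisfies
$$\Big|\frac{\langle\Psi,q(1)\Psi\rangle}{|\T|}-\frac{\mu|\mu|}\pi\Big|\le\ve\mu^2 .$$
\end{corollary}

In particular the charge gap of the infinite sheet, that is, the length of the interval of chemical potentials at which it stays neutral, is $O(g^N)$ for every $N$.

The main step in the proofs is to remove the Dirac sea. In \eqref{qtilde} we define a density $\tilde q_x$, depending on a small parameter $\delta$, which counts the electrons minus the holes near $x$. Unlike $q_x$, it creates no pairs and it annihilates the free Dirac sea. We set
$$\tilde H=H_0+\frac g2\sum_{x,y}w_1(x-y)\,\tilde q_x\tilde q_y\ \ge\ H_0\ \ge\ 0 .$$

\begin{theorem}\label{dressing}
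Let $N\in\N$ and $0<\delta\le\frac1{100N}$. There exists $C>0$ such that for all $0<g\le\frac13$ and all $R$ one can find a unitary operator $\cU$ and a real number $e$ with
\begin{align}
\pm\big(\cU^*H\cU-e-\tilde H\big)&\le C|\log g|^C\big(g\tilde H+g^NR^2\big),\label{dress1}\\
\pm\big(\cU^*q(f)\cU-\tilde q(f)\big)&\le C|\log g|^C\big(gH_0+g^{-\frac12}\|\nabla f\|_{3/2}^{3/2}+g^N\|f\|_1\big)\qquad\forall f:\Lambda\to\R.\label{dress2}
\end{align}
\end{theorem}

These are operator inequalities on the whole Fock space. We build $\cU$ by lowering an energy cut--off step by step. This is the idea of the similarity renormalization of G{\l}azek and Wilson \cite{GW} and Wegner \cite{Weg}. Rigorous unitary transformations of gapped lattice models are constructed in \cite{DFFR}, and the inversion of $[H_0,\cdot]$ by a smooth filter is borrowed from \cite{HW}. The power counting, and the use of the lattice symmetries to exclude a mass term, follow \cite{GM}. To handle the Coulomb interaction and to obtain inequalities we add three ingredients.
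\begin{itemize}
\item A monomial in the fields is weighted by the cost of transporting its annihilation points to its creation points, rather than by its diameter. All moments of this cost remain finite along the flow, although the interaction decays slowly.
\item Each step changes the charge density by a divergence. The Coulomb energy can therefore be kept in its original form, and its variation involves only the electric field $|x|^{-2}$. In two dimensions this field is summable up to a logarithm.
\item A term which almost conserves $H_0$ and contains a high energy particle must both create and annihilate one. It is then bounded by a number operator which commutes with all later transformations, and it leaves the flow.
\end{itemize}
The operator $\tilde H$ is then analysed with coherent states, in the spirit of \cite{Lieb}.

\begin{remark}
Our results are asymptotic as $g\to0$. They say nothing about the value $g\approx2$ of suspended graphene, and in Corollary \ref{screening} the limit $g\to0$ is taken before $r\to\infty$. Some upper bound on $L$ should be necessary, because the Fermi velocity at momentum $k$ is expected to be $1+\frac g4\log\frac1k$ (see \cite{GGV}, and \cite{HLS} for a proof in Hartree--Fock theory). We do not reach the natural threshold $g\log L\to0$. In Theorem \ref{main} we also do not treat a single impurity in a sample of superpolynomial size.
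\end{remark}

\noindent\textbf{Organization of the paper.} Section \ref{prel} introduces the cut--offs and the norms, and Section \ref{single} contains the estimates at one scale. Theorem \ref{dressing} is proved in Section \ref{flow}. Theorem \ref{uniform} and Corollary \ref{gap} are proved in Section \ref{semi}, and Theorem \ref{main} and Corollary \ref{screening} in Section \ref{limit}. Elementary bounds on $w_a$ are collected in the Appendix.

\medskip
\noindent\textbf{Notations.} In Sections \ref{prel}--\ref{semi} we fix $N$ and $\delta$ as in Theorem \ref{dressing}, and $0<g\le\frac13$.

\smallskip
\noindent\underline{Asymptotic notations}:
\begin{itemize}
\item The constants $c,C$ may depend on $N$, $\delta$, fixed cut--off functions and the order $m$ of a moment. They never depend on $g$, $R$, $f$, $\Phi$ or the scale. Absolute constants are denoted by $C_0$. A \emph{scale} is a number in $[c/R,C]$.
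\item We write $a\lesssim b$ if $a\le Cb$, $a\simeq b$ if $a\lesssim b\lesssim a$, and $a\prec b$ if $a\le C|\log g|^Cb$. The same symbols are used for self--adjoint operators. $O_\prec(b)$ is an operator of norm $\prec b$.
\end{itemize}
\underline{Lattice notations}:
\begin{itemize}
\item $|x-y|$ is the distance in $\T$, and $\zeta(x)=\pm1$ is the sign of the sublattice containing $x$. The symbol $\|\cdot\|_r$ is the $\ell^r$ norm for functions of sites or bonds, and the $L^r$ norm for functions on $\T$.
\item Bonds $b=(x,y)$ are oriented from the first sublattice to the second, and $\nabla_bf=f(y)-f(x)$. For a family $P=(P_b)$ we put $P(\nabla f)=\sum_bP_b\nabla_bf$. Choosing shortest paths in a translation covariant way, we write
\begin{equation}\label{path}
f(y)-f(x)=\sum_b\ell_b(x,y)\nabla_bf,\qquad\sum_b|\ell_b(x,y)|\lesssim|x-y| .
\end{equation}
\end{itemize}

\section{Preliminaries}\label{prel}

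\subsection*{The hopping operator}
The operator $h$ is real, $\|h\|=2$ and $\zeta h\zeta=-h$. By the lattice symmetries, $F(h)(x,x)$ does not depend on $x$. The Bloch matrix $\hat h(p)$ is off--diagonal with entries $-\omega(p)$ and $-\overline{\omega(p)}$, where $\omega(p)=\frac23\sum_ye^{ip\cdot y}$ and $y$ runs over the three neighbours of the origin. Modulo $\cL^*$ the function $\omega$ vanishes only at the Dirac points $\pm p_*=\pm(0,\frac{4\pi}{3\sqrt3})$, and $|\omega(\pm p_*+p)|=|p|+O(|p|^2)$. Since $3\nmid R$, we have $\min\operatorname{spec}|h|\simeq1/R$. Counting the points of $(R\cL)^*$ in two discs gives
\begin{equation}\label{dos}
\Big|2\cdot\mathbf 1_{(0,t]}(h)(x,x)-\frac{\mathsf A}\pi t^2\Big|\le C_0\Big(t^3+\frac tR\Big),\qquad t>0 .
\end{equation}

\begin{lemma}\label{kernel}
If $F\in C_c^\infty([-C,C])$ and $\ka$ is a scale, then for every $m\in\N$
$$|F(h/\ka)(x,y)|\lesssim\|F\|_{C^{m+5}}\,\ka^2(1+\ka|x-y|)^{-m}.$$
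\end{lemma}
\begin{proof}
The matrix $F(\hat h(p)/\ka)$ is supported in a set of area $\lesssim\ka^2$ of the Brillouin zone. Write it as a Fourier integral of $e^{it\hat h(p)/\ka}$. Duhamel's formula shows that its derivatives of order $l\le m+3$ are $\lesssim\|F\|_{C^{m+5}}\ka^{-l}$. Integration by parts gives the bound on the infinite lattice with exponent $m+3$. It remains to sum over the periods, using $\ka R\ge c$.
\end{proof}

Let $c=\mathbf 1(h>0)\psi+\mathbf 1(h<0)\psi^*$. The operators $c_{x\sigma}$ satisfy the canonical anticommutation relations. They annihilate electrons and holes, and their vacuum $\Omega$ is the free Dirac sea. Writing $d\Gamma(T)=\sum T(x,y)c^*_{x\sigma}c_{y\sigma}$, we have $H_0=d\Gamma(|h|)$. We put
$$\cN_\lambda=d\Gamma\big(\mathbf 1(|h|\ge\lambda)\big),\qquad\text{so that}\qquad\lambda\cN_\lambda\le H_0 .$$

\subsection*{Cut--offs and densities}
Fix a smooth even function $\vartheta:\R\to[0,\frac\pi2]$ which vanishes on $[-1,1]$ and equals $\frac\pi2$ for $|t|\ge1+\delta$. Set $\chi=\cos\vartheta$ and $\theta(t)=\mathbf 1_{t>0}\,\chi(\frac t{1+\delta})\sin\vartheta(t)$. Then $\theta$ is smooth, it is supported in $[1,(1+\delta)^2]$, and $\theta(t)^2=\chi(\frac t{1+\delta})^2-\chi(t)^2$ for $t>0$. The index $s$ always runs over $\mathbb S=\{\pm(1+\delta)^l:l\in\mathbb Z\}$. With $\chi_\ka=\chi(h/\ka)$ and $\theta_s=\theta(h/s)$ we have
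$$\chi_\ka^2+\sum_{|s|\ge\ka}\theta_s^2=\sum_s\theta_s^2=1\qquad\text{for }0<\ka\in\mathbb S .$$
We define
\begin{equation}\label{qtilde}
q^\ka(f)=Q\Big(\chi_\ka f\chi_\ka+\sum_{|s|\ge\ka}\theta_sf\theta_s\Big),\qquad\tilde q(f)=Q\Big(\sum_s\theta_sf\theta_s\Big),
\end{equation}
and $q_x^\ka=q^\ka(\mathbf 1_x)$, $\tilde q_x=\tilde q(\mathbf 1_x)$. These densities have norm at most one, and $q^\ka=q$ if $\ka\ge2$. Let
$$\mathsf n_{x,s}=d\Gamma(\theta_s\mathbf 1_x\theta_s),\qquad d_s=2\theta_s^2(x,x)=d_{-s}.$$
Then $Q(\theta_s\mathbf 1_x\theta_s)=\sgn(s)(\mathsf n_{x,s}-d_s/2)$, and therefore
\begin{equation}\label{occ}
\tilde q_x=\sum_s\sgn(s)\,\mathsf n_{x,s},\qquad0\le\mathsf n_{x,s}\le d_s,\qquad\sum_{x,s}|s|\,\mathsf n_{x,s}\le H_0 .
\end{equation}

We split the interaction as $w_1=w^<+w^>$, with $w^>:=w_{g^{-N}}$. Both parts have non--negative Fourier coefficients. For any such kernel $w$ and any self--adjoint operators $r_x$, the expression
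$$\cC[r;w]:=\frac12\sum_{x,y}w(x-y)r_xr_y$$
is a non--negative combination of the squares $r(f)^2$, where $r(f)=\sum_xf(x)r_x$ and $f$ is $\cos(p\cdot x)$ or $\sin(p\cdot x)$. Put $v_x=w^<(\cdot-x)$. By Lemma \ref{coulomb},
\begin{equation}\label{short}
\|v_x\|_1\lesssim g^{-N},\qquad\sum_b|\nabla_bv_x|\prec1,\qquad\sum_x|\nabla_bv_x|\prec1,
\end{equation}
and
\begin{equation}\label{long}
\big\|\cC[r;w^>]\big\|\lesssim g^NR^2\max_b\|P_b\|^2\qquad\text{if }r(f)=P(\nabla f)\text{ for all }f .
\end{equation}

\subsection*{Kernels and norms}
For $i=(x,\sigma,\epsilon)$ let $\psi_i=\psi^*_{x\sigma}$ if $\epsilon=+1$ and $\psi_i=\psi_{x\sigma}$ if $\epsilon=-1$. Every operator has a unique expansion
$$A=\sum_{n\ge0}\ \sum_{\bi=(i_1,\dots,i_n)}A_n(\bi)\,\psi_{i_1}\cdots\psi_{i_n}$$
with antisymmetric kernels $A_n$. The constant term $A_0$ is the normalized trace of $A$, and the \emph{degree} of $A$ is the largest $n$ with $A_n\ne0$. We only consider operators commuting with $q(1)$. Their kernels live on strings for which the measure $\beta_\bi=\sum_l\epsilon_l\mathbf 1_{x_l}$ has total mass zero; in particular $n$ is even. Let $\mathrm d(\bi)$ be the least total length of a matching between the creation points and the annihilation points of $\bi$. By Kantorovich--Rubinstein duality,
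$$\mathrm d(\bi)=\sup\{\beta_\bi(f):\operatorname{Lip}f\le1\},$$
so that $\mathrm d(\bi)$ is a norm of $\beta_\bi$. We set
$$\|A\|_{\ka,m}=\sum_n\ka^n\sum_\bi|A_n(\bi)|\big(1+\ka\,\mathrm d(\bi)\big)^m .$$

We say that $A$ has \emph{band} at most $\lambda$ if its kernels are unchanged when $\mathbf 1(|h|\le\lambda)$ is applied in any variable. Such an operator commutes with all modes of energy $|h|>\lambda$. We say that $A$ has \emph{frequency} at most $\lambda$ if it lies in the spectral subspace $[-\lambda,\lambda]$ of $\ad:=[H_0,\cdot]$. Frequency bounds add under products. For a scale $\ka$ we write
\begin{itemize}
\item $A\in\cO_\ka(a)$ if $A$ has degree at most $C$ and band at most $C\ka$, and $\|A\|_{\ka,m}\prec a$ for every $m$;
\item $A\in\cT_\ka(a)$ if $A$ is translation invariant and $A\in\cO_\ka(a\ka^2R^2)$.
\end{itemize}
Thus an element of $\cT_\ka(a)$ has size $a$ per cell of side $1/\ka$. Comparable scales give the same classes. A \emph{polarization} at scale $\ka$ is a translation covariant family of self--adjoint operators $P_b\in\cO_\ka(\ka)$, indexed by the bonds.

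An operator is \emph{invariant} if it is fixed by the spin rotations, the translations in $\cL$, the rotation by $2\pi/3$ about the origin, complex conjugation of the kernels, and the particle--hole automorphism $\psi_{x\sigma}\mapsto\zeta(x)\psi^*_{x\sigma}$. The last symmetry changes the sign of $q^\ka(f)$, because $\zeta\theta_s\zeta=\theta_{-s}$ and $\zeta\chi_\ka\zeta=\chi_\ka$. The others leave $q^\ka(f)$ unchanged, apart from moving $f$. Hence $H_0$ and
$$\cC^\ka:=\cC[q^\ka;w^<]$$
are invariant. A polarization is \emph{odd} if the particle--hole automorphism changes the sign of $P(\nabla f)$ for every $f$.

\section{Single scale estimates}\label{single}

Throughout this section $\ka$ is a scale. We begin with the algebraic properties of the classes.

\begin{lemma}\label{algebra}
Let $A\in\cO_\ka(a)$. The following statements hold:
\begin{itemize}
\item[$(i)$] $\|A\|\prec a$;
\item[$(ii)$] if $B\in\cO_\ka(a')$, then $AB\in\cO_\ka(aa')$;
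\item[$(iii)$] if $B\in\cT_\ka(a')$, then $[A,B]\in\cO_\ka(aa')$;
\item[$(iv)$] if $F$ is a fixed smooth function, then $F(\ad/\ka)A\in\cO_\ka(a)$, and the degree, band and frequency do not increase.
\end{itemize}
\end{lemma}
\begin{proof}
In the expansion of $A$ we may replace $\psi_i$ by $(\chi_{C\ka}\psi)_i$, which has norm $\lesssim\ka$ by Lemma \ref{kernel}. This proves $(i)$.

By Wick's theorem for antisymmetrized products, the kernels of $AB$ are finite linear combinations of antisymmetrizations of
$$\sum_{\mathbf u,\mathbf v}A_n(\bi,\mathbf u)\prod_{l=1}^r\{\psi_{u_l},\psi_{v_l}\}\,B_{n'}(\mathbf v,\mathbf j),\qquad r\ge0 .$$
Each anticommutator joins two opposite charges. By the band condition it can be replaced by the kernel of $\chi_{C\ka}$, which is $\lesssim\ka^2(1+\ka|u_l-v_l|)^{-m-3}$; here $|u_l-v_l|$ is the distance between the two sites. Moreover
\begin{equation}\label{triangle}
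\mathrm d(\bi,\mathbf j)\le\mathrm d(\bi,\mathbf u)+\mathrm d(\mathbf v,\mathbf j)+\sum_l|u_l-v_l| .
\end{equation}
The factor $\ka^{2r}$ compensates for the $2r$ variables that are lost, so $\|AB\|_{\ka,m}\lesssim\|A\|_{\ka,m}\|B\|_{\ka,m}$. This is $(ii)$.

In the commutator the terms with $r=0$ cancel, since $n$ and $n'$ are even. In particular the degree drops by at least two. For $r\ge1$ we first sum the weighted kernel of $B$ with $v_1$ fixed. By translation invariance this gives at most $R^{-2}\|B\|_{\ka,m}$. The sum of $(1+\ka|u_1-v_1|)^{-3}$ over $v_1$ is $\lesssim\ka^{-2}$, and $(iii)$ follows.

The frequency of $A$ is $\lesssim\ka$, so in $(iv)$ we may assume that $F$ has compact support. Then $F(\ad/\ka)A$ is an integral of $e^{itH_0/\ka}Ae^{-itH_0/\ka}$ against a Schwartz function of $t$. The evolution applies $e^{\pm ith/\ka}\chi_{C\ka}$ to each variable. Moving one point of a string by a distance $r$ changes $\mathrm d$ by at most $r$. Hence, by Lemma \ref{kernel}, the evolution multiplies $\|A\|_{\ka,m}$ by at most $C(1+|t|)^C$.
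\end{proof}

Next we lower the band. Let $:\cdots:$ denote normal ordering with respect to $\Omega$, and define a linear map $\Gamma_\lambda$ by
$$\Gamma_\lambda\big(:\psi_{i_1}\cdots\psi_{i_n}:\big)=\ :(\chi_\lambda\psi)_{i_1}\cdots(\chi_\lambda\psi)_{i_n}:\,,\qquad\Gamma_\lambda1=1 .$$
It commutes with $\ad$, with taking adjoints and with the symmetries. Its values have band at most $(1+\delta)\lambda$, and $\Gamma_{\lambda'}\Gamma_\lambda=\Gamma_{\lambda'}$ if $\lambda'\le\lambda/2$. We write $\Gamma^\circ_\lambda A$ for $\Gamma_\lambda A$ minus its constant term. It is essential that the constants in the next lemma do not depend on the ratio $\lambda/\ka$.

\begin{lemma}\label{trunc}
Let $\lambda\lesssim\ka$ be a scale and $A\in\cO_\ka(a)$. Then the part of $\Gamma_\lambda A$ of degree $n$ belongs to $\cO_\lambda((\lambda/\ka)^na)$. If $A$ is self--adjoint and invariant, the part of degree two belongs to $\cO_\lambda((\lambda/\ka)^3a)$. In particular:
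\begin{itemize}
\item[$(i)$] $\Gamma_\lambda^\circ$ maps self--adjoint invariant elements of $\cT_\ka(\ka)$ into $\cT_\lambda(\lambda)$;
\item[$(ii)$] $\Gamma_\lambda^\circ$ maps polarizations at scale $\ka$ to polarizations at scale $\lambda$.
\end{itemize}
\end{lemma}
\begin{proof}
We pass from antisymmetric to normal order, apply $\chi_\lambda$, and pass back. The result is that $\Gamma_\lambda$ first contracts any number of pairs of opposite charges with the kernel of
$$\Theta=\tfrac12\sgn(h)(1-\chi_\lambda^2)\chi_{C\ka},$$
up to signs, and then applies $\chi_\lambda$ to the remaining variables. Let $A'_n$ be the kernels obtained after the contractions. We use the submultiplicative weight $\varpi(r)=(1+\ka r)(1+\lambda r)^m$. A dyadic decomposition of $\Theta$ and Lemma \ref{kernel} give
$$|\Theta(x,y)|\lesssim\sum_{\lambda\le\nu=2^l\lambda\lesssim\ka}\nu^2(1+\nu|x-y|)^{-m-1}\lesssim\frac{\ka^2}{\varpi(|x-y|)} .$$
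By the triangle inequality for $\mathrm d$, as in \eqref{triangle}, it follows that
\begin{equation}\label{contracted}
\ka^n\sum_\bi|A'_n(\bi)|\,\varpi(\mathrm d(\bi))\lesssim\|A\|_{\ka,m+1}\prec a .
\end{equation}
The action of $\chi_\lambda$ on a variable is bounded for the weight $(1+\lambda\mathrm d)^m$. The first assertion follows.

Suppose now that $A$ is self--adjoint and invariant. The contractions respect the symmetries, so $A_2'$ is the kernel of $Q(\Sigma)$ with $\Sigma$ real, symmetric, and invariant under translations and the rotation. The particle--hole symmetry gives $\zeta\Sigma\zeta=-\Sigma$. Thus $\Sigma$ only connects different sublattices. We lift $\Sigma$ to the infinite lattice by sharing $\Sigma(0,y)$ equally among the representatives of $y$ closest to the origin. The lift is rotation invariant, and its Bloch matrix is off--diagonal with entry $\hat\Sigma(p)=\sum_y\Sigma(0,y)e^{ip\cdot y}$. On the second sublattice the rotation multiplies $e^{ip_*\cdot y}$ by $e^{2\pi i/3}$. Hence
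$$\hat\Sigma(\pm p_*)=0 .$$
Put $\alpha=a(\ka R)^{-2}$. By \eqref{contracted} we have $|\nabla^l\hat\Sigma|\prec\alpha\ka^{-1}\lambda^{1-l}$ for every $l\ge1$. Since $\hat\Sigma(\pm p_*)=0$, the same bound holds with $l=0$ on the support of $\chi(\hat h(p)/\lambda)$. Integrating by parts and summing over the periods as in Lemma \ref{kernel}, we get
$$|(\chi_\lambda\Sigma\chi_\lambda)(x,y)|\prec\alpha\,\frac\lambda\ka\,\lambda^2(1+\lambda|x-y|)^{-m-3}.$$
Therefore $\|Q(\chi_\lambda\Sigma\chi_\lambda)\|_{\lambda,m}\prec\lambda^2R^2\alpha\lambda/\ka=(\lambda/\ka)^3a$.
\end{proof}

The terms discarded by $\Gamma_\lambda$ are controlled by the number of high energy particles.

\begin{lemma}\label{freeze}
Let $\lambda\simeq\ka$ and let $n_*$ be a fixed integer.
\begin{itemize}
\item[$(i)$] If $A\in\cT_\ka(\ka)$ is self--adjoint, has degree at most $n_*$ and frequency at most $\lambda/2$, then
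$$\pm(A-\Gamma_\lambda A)\prec\ka\,\cN_{\lambda/4n_*} .$$
\item[$(ii)$] If $P$ is a polarization at scale $\ka$ of degree at most $n_*$, then for every real $f$
$$\pm\big(P(\nabla f)-\Gamma_\lambda P(\nabla f)\big)\prec g\ka\,\cN_{\lambda/4n_*}+g^{-\frac12}\|\nabla f\|^{3/2}_{3/2} .$$
\end{itemize}
\end{lemma}
\begin{proof}
$(i)$ Write $A-\Gamma_\lambda A=\sum_{n}\sum_\bi B_n(\bi):\psi_{i_1}\cdots\psi_{i_n}:$. Normal ordering produces contractions with $\frac12\sgn(h)\chi_{C\ka}$, whose entries are $\lesssim\ka^2$ by Lemma \ref{kernel} and the Cauchy--Schwarz inequality. Hence the $B_n$ are translation invariant and $\ka^n\|B_n\|_1\prec\ka^3R^2$. We replace each field by
$$(\chi_{C\ka}\psi)_i=\phi_i^0+\phi_i^++\phi_i^-,$$
where $\phi^0=\chi_{\lambda/4n_*}\psi$, and $\phi^+$, $\phi^-$ are the creation and annihilation parts of the rest with respect to $\Omega$. All three have norm $\lesssim\ka$. For a unit vector $\Psi$, the numbers $\alpha_i=\|\phi^-_i\Psi\|+\|(\phi_i^+)^*\Psi\|$ satisfy
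\begin{equation}\label{alpha}
\sum_i\alpha_i^2\lesssim\langle\Psi,\cN_{\lambda/4n_*}\Psi\rangle .
\end{equation}

Expand $A-\Gamma_\lambda A$ in normal ordered monomials of eigenmodes of $h$. These monomials are linearly independent eigenvectors of both $\ad$ and $\Gamma_\lambda$. Each one that occurs contains a mode of energy larger than $\lambda$, and its created and annihilated energies differ by at most $\lambda/2$. It therefore contains both a creation operator and an annihilation operator of energy at least $\lambda/2n_*$, and $\chi_{\lambda/4n_*}$ vanishes on such modes. Consequently the sum of the terms without a factor $\phi^+$ is zero. So is the sum of the terms without $\phi^-$, and the sum of the terms with neither. Only terms containing both factors remain.

In each of these we move one $\phi^+$ to the far left and one $\phi^-$ to the far right. This gives
$$|\langle\Psi,(A-\Gamma_\lambda A)\Psi\rangle|\lesssim\sum_n\ka^{n-2}\sum_\bi|B_n(\bi)|\sum_l\alpha_{i_l}^2\prec\ka\sum_i\alpha_i^2,$$
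where we used translation invariance. Now apply \eqref{alpha}.

$(ii)$ By Lemmas \ref{algebra} and \ref{trunc} we have $\|P_b-\Gamma_\lambda P_b\|\prec\ka$. A bond with $|\nabla_bf|\ge g\ka^2$ thus contributes $\prec\ka|\nabla_bf|\le g^{-1/2}|\nabla_bf|^{3/2}$. Let $\sum'$ denote the sum over the other bonds. The normal kernels $B_{b,n}$ of $P_b-\Gamma_\lambda P_b$ satisfy $\ka^{n-1}\|B_{b,n}\|_1\prec1$. As above, only terms with at least one factor $\phi^\pm$ remain. The expectation of $\sum'_b(P_b-\Gamma_\lambda P_b)\nabla_bf$ is therefore bounded in absolute value by
$$C\sum_b{}'\,|\nabla_bf|\sum_n\ka^{n-1}\sum_\bi|B_{b,n}(\bi)|\sum_l\alpha_{i_l}\prec\Big(\sum_b{}'\,|\nabla_bf|^2\Big)^{\frac12}\Big(\sum_i\alpha_i^2\Big)^{\frac12}.$$
Here we used Schur's test: by covariance, the sum over $b$ and $\bi$ with $i_l$ fixed obeys the same bound as the sum over $\bi$ with $b$ fixed. The right hand side is at most $g\ka\sum\alpha_i^2+(g\ka)^{-1}\sum'|\nabla_bf|^2$. On these bonds $(g\ka)^{-1}|\nabla_bf|^2\le g^{-1/2}|\nabla_bf|^{3/2}$, which completes the proof.
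\end{proof}

The last lemma of this section expresses the conservation of charge.

\begin{lemma}\label{neutral}
Let $T(f)=\sum_l\pm F_l(h/\ka)fF_l(h/\ka)$ be a finite sum with fixed real $F_l\in C_c^\infty(\R)$. Then $Q(T(\mathbf 1_x))\in\cO_\ka(\ka^2)$. Moreover:
\begin{itemize}
\item[$(i)$] if $T(1)=0$, then $Q(T(f))=P(\nabla f)$ for all $f$, where $P$ is a polarization of degree two;
\item[$(ii)$] if $S=-S^*\in\cT_\ka(1)$ and $T(1)=1$ on the band of $S$, then $[Q(T(f)),S]=P(\nabla f)$ for all $f$, where $P$ is a polarization whose degree does not exceed that of $S$.
\end{itemize}
\end{lemma}
\begin{proof}
By Lemma \ref{kernel}, $|T(\mathbf 1_z)(x,y)|\lesssim\ka^4(1+\ka|x-z|+\ka|y-z|)^{-m}$ for every $m$. This gives the first claim. Expanding $f(z)-f(x)$ by \eqref{path}, we find
$$T(f)(x,y)=f(x)\,T(1)(x,y)+\sum_bT_b(x,y)\nabla_bf,\qquad\sum_b|T_b(x,y)|\lesssim\ka(1+\ka|x-y|)^{-m}.$$
In case $(i)$ we take $P_b=Q(T_b)$.

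In case $(ii)$ the kernel of the commutator is obtained by applying $\epsilon_lT(f)$ to the $l$-th variable of $S_n$ and summing over $l$. The term $f(x)T(1)(x,y)$ contributes $\beta_\bi(f)S_n(\bi)$. Using \eqref{path} along an optimal matching, we write $\beta_\bi(f)=\sum_b\ell_b(\bi)\nabla_bf$ with $\sum_b|\ell_b(\bi)|\lesssim\mathrm d(\bi)$. Together with the terms $T_b$, this defines operators $P_b$ with $\sum_b\|P_b\|_{\ka,m}\lesssim\ka^{-1}\|S\|_{\ka,m+1}$.

In both cases $\sum_b\|P_b\|_{\ka,m}\prec\ka R^2$. We now apply $\chi_{C\ka}$ to all variables of $P_b$, take the self--adjoint part, and average the family over the translations. None of these operations changes $P(\nabla f)$. The resulting family is covariant, and so $\|P_b\|_{\ka,m}\prec\ka$ for each $b$.
\end{proof}

\section{Dressing of the Dirac sea}\label{flow}

In this section we prove Theorem \ref{dressing}. We expand to order $2N$ in $g$. Only the explicit powers of $g$ are counted, while $w^<$ is kept fixed. Let
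$$n_*=4N+2,\qquad K=32N,\qquad K'=8n_*K,$$
and fix a power $M\ge K'$ of $1+\delta$. One step of the flow goes from a scale $\ka\in\mathbb S$ to $\ka'=\ka/M$. For $1\le k\le2N$ we use the following terms.
\begin{itemize}
\item An \emph{interaction of order $k$} is a self--adjoint invariant element of $\cT_\ka(\ka)$ with degree at most $2k+2$ and frequency at most $8k\ka$.
\item A \emph{generator of order $k$} is an anti--self--adjoint invariant element of $\cT_\ka(1)$ with the same bounds on degree and frequency, and with band at most $(1+\delta)K\ka$.
\item A \emph{polarization of order $k$} is an odd polarization of degree at most $2k+2$. Here $k=0$ is also allowed.
\end{itemize}

\begin{lemma}\label{step}
Let $W=\sum_{k=1}^{2N}g^kW_k$, $S=\sum_{k=1}^{2N}g^kS_k$ and $P=\sum_{k=0}^{2N}g^kP_k$, where $W_k$, $S_k$, $P_k$ are respectively an interaction, a generator and a polarization of order $k$ at scale $\ka$. Then
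\begin{align}
e^{-S}(H_0+g\cC^\ka+W)e^S&=H_0+g\cC^{\ka'}+\sum_{k=1}^{2N}g^k\big([H_0,S_k]+W_k+Y_k\big)+\mathcal R+O_\prec(g^NR^2),\label{stepH}\\
e^{-S}\big(q^\ka(f)+P(\nabla f)\big)e^S&=q^{\ka'}(f)+\sum_{k=0}^{2N}g^k(P_k+X_k)(\nabla f)+O_\prec(g^N\|f\|_1),\label{stepq}\\
e^{-S}q^\ka(f)e^S&=q^{\ka'}(f)+\hat P(\nabla f),\label{stepexact}
\end{align}
where $\pm\mathcal R\prec g\ka\cN_\ka$ and $\|\hat P_b\|\prec1$. The operator $Y_k$ is an interaction of order $k$; it depends, together with its bounds, only on $W_l$ and $S_l$ with $l<k$. The family $X_k$ is a polarization of order $k$; it depends, together with its bounds, only on $S$ and on $P_l$ with $l<k$.
\end{lemma}
\begin{proof}
Write $\mathsf L A=[A,S]$. Since $e^{tS}$ is unitary, Taylor's formula gives
\begin{equation}\label{taylor}
\Big\|e^{-S}Ae^S-\sum_{r=0}^{2N}\frac{\mathsf L^rA}{r!}\Big\|\le\|\mathsf L^{2N+1}A\| .
\end{equation}
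The right hand side, as well as the terms of order higher than $2N$ in the sum, will always be estimated by Lemma \ref{algebra} $(iii)$ and $(i)$.

\smallskip
\noindent\underline{The density.} The terms of $q^\ka(f)$ with $|s|\ge2K\ka$ commute with every $S_k$. In a commutator with $S_k$ we may thus replace $q^\ka(f)$ by $Q(T(f))$, where
$$T(f)=\chi_\ka f\chi_\ka+\sum_{\ka\le|s|<2K\ka}\theta_sf\theta_s .$$
The band of $Q(T(f))$ is smaller than $4K\ka$, and $T(1)=1$ on the band of $S_k$. Let $\xi_0=q^\ka-q^{\ka'}$. For $1\le k\le2N$ let $\xi_k(f)$ be the coefficient of $g^k$ in $\sum_{r\ge1}\mathsf L^rQ(T(f))/r!$. By Lemmas \ref{neutral} and \ref{algebra},
\begin{equation}\label{xi}
\xi_k(\mathbf 1_x)\in\cO_\ka(\ka^2),\qquad\xi_k(f)=\Xi_k(\nabla f)\quad\text{for a polarization $\Xi_k$ of order $k$.}
\end{equation}
The band of $\xi_k(f)$ is smaller than $4K\ka$. If $|s|<4K\ka$, the support of $\theta(\cdot/s)$ has length at most $12\delta K\ka\le4\ka$. Hence $\xi_0(f)$ and $Q(T(f))$ have frequency at most $4\ka$, and $\xi_k(f)$ has frequency at most $(8k+4)\ka$. With $\xi=\sum_{k=0}^{2N}g^k\xi_k$, estimate \eqref{taylor} yields
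\begin{equation}\label{qx}
e^{-S}q_x^\ka e^S=q_x^{\ka'}+\xi(\mathbf 1_x)+O_\prec(g^{2N+1}).
\end{equation}
Expanding $e^{-S}P_be^S$ in the same way and using $\|\nabla f\|_1\lesssim\|f\|_1$, we obtain \eqref{stepq}. Formula \eqref{stepexact} follows from Lemma \ref{neutral} and the identity
$$e^{-S}q^\ka(f)e^S=q^{\ka'}(f)+\xi_0(f)+\int_0^1e^{-tS}[Q(T(f)),S]e^{tS}dt .$$

\noindent\underline{The Coulomb energy.} By \eqref{qx} and the first bound in \eqref{short},
$$e^{-S}\cC^\ka e^S=\cC^{\ka'}+\frac12\sum_x\big\{q_x^{\ka'},\xi(v_x)\big\}+\frac12\sum_x\xi(\mathbf 1_x)\xi(v_x)+O_\prec(g^NR^2).$$
By \eqref{xi} and the second bound in \eqref{short},
\begin{equation}\label{field}
\xi_k(v_x)=\Xi_k(\nabla v_x)\in\cO_\ka(\ka).
\end{equation}
Split $q_x^{\ka'}=q_x^{\rm lo}+q_x^{\rm hi}$, where $q_x^{\rm hi}=\sum_{|s|\ge4K\ka}\sgn(s)\mathsf n_{x,s}$. Each of these $\mathsf n_{x,s}$ is non--negative and commutes with $\xi(v_x)$. Therefore $\mathcal R:=g\sum_xq_x^{\rm hi}\,\xi(v_x)$ satisfies
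$$\pm\mathcal R\prec g\ka\sum_x\sum_{|s|\ge4K\ka}\mathsf n_{x,s}\le g\ka\,\cN_\ka .$$
The operator $q_x^{\rm lo}$ belongs to $\cO_\ka(\ka^2)$, and has degree two and frequency at most $4\ka$. The remaining coefficient of $g^k$ in $g(e^{-S}\cC^\ka e^S-\cC^{\ka'})$ is
\begin{equation}\label{Ycoul}
\frac12\sum_x\Big(\big\{q_x^{\rm lo},\xi_{k-1}(v_x)\big\}+\sum_{l+l'=k-1}\xi_l(\mathbf 1_x)\,\xi_{l'}(v_x)\Big),
\end{equation}
where $\xi_l=0$ for $l>2N$. By \eqref{xi}, \eqref{field} and Lemma \ref{algebra} $(ii)$, each summand is in $\cO_\ka(\ka^3)$. So \eqref{Ycoul} belongs to $\cT_\ka(\ka)$. It is self--adjoint and invariant, its degree is at most $2k+2$, and its frequency is at most $8k\ka$. The terms with $k>2N$ contribute $O_\prec(g^{2N+1}R^2)$.

\smallskip
\noindent\underline{The other terms.} We have $[H_0,S_l]\in\cT_\ka(\ka)$ by Lemma \ref{algebra} $(iv)$. Apply \eqref{taylor} to $H_0+W$; the remainder is $O_\prec(g^{2N+1}R^2)$. The coefficient of $g^k$ is $[H_0,S_k]+W_k$ plus nested commutators which involve only orders $l<k$. These commutators are interactions of order $k$ by Lemma \ref{algebra} $(iii)$. Adding \eqref{Ycoul} to them we obtain $Y_k$, and \eqref{stepH} is proved.
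\end{proof}

\medskip
\noindent\textbf{\large Proof of Theorem \ref{dressing}.}
\begin{proof}
Let $\ka_0$ be the smallest element of $\mathbb S$ with $\ka_0\ge2$, and let $\ka_j=M^{-j}\ka_0$. Let $J$ be the first index for which
\begin{equation}\label{stop}
\ka_J\le g^{2N}\qquad\text{or}\qquad2K'\ka_J<\min\operatorname{spec}|h| .
\end{equation}
Then $J\prec1$, and $\ka_0,\dots,\ka_J$ are scales. The maps $\Pi_j=\chi(\ad/\ka_j)\,\Gamma^\circ_{K'\ka_j}$ satisfy $\Pi_j\Pi_i=\Pi_j$ for $i<j$.

\smallskip
\noindent\underline{Step 1: construction of the flow.} Put $W_{0,k}=0$. For $0\le j<J$ define
\begin{equation}\label{recursion}
A_{j,k}=W_{j,k}+Y_{j,k},\qquad S_{j,k}=-\frac{1-\chi(\ad/\ka_{j+1})}{\ad}\,\Gamma_{K\ka_j}A_{j,k},\qquad W_{j+1,k}=\Pi_{j+1}A_{j,k},
\end{equation}
where $Y_{j,k}$ is given by Lemma \ref{step} at scale $\ka_j$. We claim that $W_{j,k}$ and $S_{j,k}$ are an interaction and a generator of order $k$ at scale $\ka_j$, with constants independent of $j$.

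We argue by induction on $k$. If the claim holds for all lower orders, then $Y_{j,k}$ is an interaction of order $k$, uniformly in $j$. Solving the recursion, we get
$$W_{j,k}=\sum_{i<j}\Pi_jY_{i,k}.$$
By Lemma \ref{trunc} $(i)$ and Lemma \ref{algebra} $(iv)$, each term belongs to $\cT_{\ka_j}(\ka_j)$, uniformly in $i$ and $j$, and has frequency at most $2\ka_j$. There are at most $J\prec1$ terms. This proves the claim for $W_{j,k}$. The claim for $S_{j,k}$ follows from the same two lemmas, because $t\mapsto(1-\chi(Mt))/t$ is smooth, real and odd.

Let $S_j=\sum_kg^kS_{j,k}$ and $W_j=\sum_kg^kW_{j,k}$. We also define
$$P_{0,k}=0,\qquad P_{j+1,k}=\Gamma^\circ_{K'\ka_{j+1}}(P_{j,k}+X_{j,k}),\qquad P_j=\sum_kg^kP_{j,k}.$$
Then $P_{j,k}=\sum_{i<j}\Gamma^\circ_{K'\ka_j}X_{i,k}$. By induction on $k$ and Lemma \ref{trunc} $(ii)$, this is a polarization of order $k$ at scale $\ka_j$, uniformly in $j$.

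\smallskip
\noindent\underline{Step 2: the discarded terms.} Fix $j<J$ and write $\ka=\ka_j$, $\ka'=\ka_{j+1}$, $A=A_{j,k}$. By \eqref{recursion},
$$[H_0,S_{j,k}]+A=(1-\Gamma_{K\ka})A+(1-\Gamma_{K'\ka'})\,\chi(\ad/\ka')\,\Gamma_{K\ka}A+W_{j+1,k}+\text{const}.$$
The frequency of $A$ is at most $16N\ka=K\ka/2$, and that of $\chi(\ad/\ka')\Gamma_{K\ka}A$ is at most $2\ka'\le K'\ka'/2$. So Lemma \ref{freeze} $(i)$ applies to the first two terms. The thresholds it produces are $K\ka/4n_*\ge\ka\ge2K\ka'$ and $K'\ka'/4n_*=2K\ka'$. Put $\cN^{(j)}=\ka_j\,\cN_{2K\ka_{j+1}}$. Then \eqref{stepH} becomes
\begin{equation}\label{oneH}
e^{-S_j}(H_0+g\cC^{\ka_j}+W_j)e^{S_j}=H_0+g\cC^{\ka_{j+1}}+W_{j+1}+e_j+\mathcal R_j,\qquad\pm\mathcal R_j\prec g\,\cN^{(j)}+g^NR^2,
\end{equation}
with $e_j\in\R$. The operator $\Gamma_{K'\ka'}(P_{j,k}+X_{j,k})(\nabla f)$ changes sign under the particle--hole automorphism. Its trace therefore vanishes, and it equals $P_{j+1,k}(\nabla f)$. By \eqref{stepq} and Lemma \ref{freeze} $(ii)$,
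\begin{equation}\label{oneq}
\begin{gathered}
e^{-S_j}\big(q^{\ka_j}(f)+P_j(\nabla f)\big)e^{S_j}=q^{\ka_{j+1}}(f)+P_{j+1}(\nabla f)+\mathcal R_j(f),\\
\pm\mathcal R_j(f)\prec g\,\cN^{(j)}+g^{-\frac12}\|\nabla f\|_{3/2}^{3/2}+g^N\|f\|_1 .
\end{gathered}
\end{equation}

\noindent\underline{Step 3: iteration.} Let $\cU=e^{S_0}e^{S_1}\cdots e^{S_{J-1}}$ and $e=\sum_je_j$. For $i>j$ the band of $S_i$ is smaller than $2K\ka_{j+1}$, so $S_i$ commutes with $\cN^{(j)}$. The bounds on $\mathcal R_j$ and $\mathcal R_j(f)$ are therefore preserved by all later conjugations. Moreover $\cN^{(j)}\lesssim H_0$.

Consider the terms left at the last scale. If the second alternative in \eqref{stop} holds, then $W_J=0$, $P_J=0$ and $q^{\ka_J}=\tilde q$. If the first one holds, then $\|W_J\|\prec g^{2N}R^2$ and $\|P_J(\nabla f)\|\prec g^{2N}\|f\|_1$. Applying Lemma \ref{neutral} $(i)$ to the non--zero terms of $\sum_{j\ge J}(q^{\ka_j}-q^{\ka_{j+1}})$, we also find
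\begin{equation}\label{last}
q^{\ka_J}(f)-\tilde q(f)=P'(\nabla f),\qquad\|P'_b\|\prec g^{2N}.
\end{equation}
By \eqref{short} this gives $\cC^{\ka_J}=\cC[\tilde q;w^<]+O_\prec(g^NR^2)$. Since $q^{\ka_0}=q$, iterating \eqref{oneq} proves \eqref{dress2}. Iterating \eqref{oneH} gives
\begin{equation}\label{shortdone}
\pm\Big(\cU^*\big(H_0+g\,\cC[q;w^<]\big)\cU-e-H_0-g\,\cC[\tilde q;w^<]\Big)\prec gH_0+g^NR^2 .
\end{equation}

\noindent\underline{Step 4: the long range part.} By \eqref{stepexact} and \eqref{last}, we have the exact identity $\cU^*q(f)\cU=\tilde q(f)+r(f)$, where $r(f)=\hat P(\nabla f)$ and $\|\hat P_b\|\prec1$. For self--adjoint $A,B$ one has $\pm((A+B)^2-A^2)\le gA^2+2g^{-1}B^2$. We apply this to each square in $\cC[\,\cdot\,;w^>]$ and use \eqref{long}. The result is
$$\pm g\big(\cU^*\cC[q;w^>]\cU-\cC[\tilde q;w^>]\big)\le g^2\,\cC[\tilde q;w^>]+2\,\cC[r;w^>]\prec g\tilde H+g^NR^2 .$$
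Together with \eqref{shortdone}, this proves \eqref{dress1}.
\end{proof}

\section{Semiclassical estimates}\label{semi}

We now compare $\tilde E(\Phi):=\min\operatorname{spec}(\tilde H-\tilde q(\Phi))$ with $\min\cF_\Phi$. In this section $\delta$ is smaller than a suitable absolute constant.

The functional $\cF_\Phi$ is continuous, coercive and strictly convex on $L^{3/2}(\T)$. Let $\rho$ be its unique minimizer. The Euler--Lagrange equation reads
\begin{equation}\label{EL}
\rho=\frac{u|u|}\pi,\qquad u=\Phi-g\,w_0*\rho .
\end{equation}

\begin{lemma}\label{minimizer}
We have $\|u\|_3\le\|\Phi\|_3$, $\ gD_0(\rho)\le\frac1\pi\|\Phi\|_3^3$, $\ \|u\|_\infty\le3\|\Phi\|_\infty$, and
\begin{equation}\label{dual}
\min\cF_\Phi=-\frac1{3\pi}\int_\T|u|^3-\frac g2D_0(\rho).
\end{equation}
\end{lemma}
\begin{proof}
Testing \eqref{EL} against $\rho$ gives $\frac1\pi\|u\|_3^3+gD_0(\rho)=\int\Phi\rho\le\frac1\pi\|\Phi\|_3\|u\|_3^2$. This implies the first two bounds and \eqref{dual}. It also shows that the mean $\bar\rho$ of $\rho$ satisfies $|\bar\rho|\le\|\Phi\|^2_\infty/\pi$.

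The function $\varphi=\Phi-u\in H^{1/2}(\T)$ solves $(-\Delta)^{1/2}\varphi=2\pi g(\rho-\bar\rho)$. Test this equation against $[\varphi-2\|\Phi\|_\infty]_+$. The left hand side is non--negative. On the set where the test function is positive we have $u<-\|\Phi\|_\infty$, hence $\rho<\bar\rho$. So this set has measure zero. The same argument applies to $-\varphi$, and thus $|\varphi|\le2\|\Phi\|_\infty$.
\end{proof}

Let $\mathcal D(t)=\sum_{0<s\le t}d_s$. Since $\mathbf 1_{(0,t]}(h)\le\sum_{0<s\le t}\theta_s^2\le\mathbf 1_{(0,(1+\delta)^2t]}(h)$, estimate \eqref{dos} gives
\begin{equation}\label{dos2}
\Big|\mathcal D(t)-\frac{\mathsf A}\pi t^2\Big|\le C_0\Big(\delta t^2+\frac tR\Big),\qquad0<t\le\delta .
\end{equation}
Consequently the function $\mathsf p(t):=\sum_{s>0}d_s[|t|-s]_+=\int_0^{|t|}\mathcal D$ satisfies
\begin{equation}\label{pressure}
\Big|\mathsf p(t)-\frac{\mathsf A}{3\pi}|t|^3\Big|\le C_0\delta|t|^3+CR^{-3},\qquad|t|\le\delta .
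\end{equation}

\begin{proposition}\label{semiclassics}
Let $\cI=\|\Phi\|_3^3+R^{-1}+g^NR^2$ and $G=G(\Phi)$. If $\|\Phi\|_\infty$ is small enough and $R\ge R_0$, both depending only on $\delta$, then
$$\big|\tilde E(\Phi)-\min\cF_\Phi\big|\le C_0\delta\|\Phi\|_3^3+CR^{-1}+C|\log g|^C\big(g\,\cI+g^{-\frac12}G\big).$$
\end{proposition}
\begin{proof}
\noindent\underline{Lower bound.} Let $\mathcal P_a$ be the periodization of the Poisson kernel $\frac a{2\pi}(a^2+|x|^2)^{-3/2}$, whose Fourier multiplier is $e^{-a|p|}$. Fix $a>1$, depending only on $\delta$, such that $\mathsf A\sum_{x\in\Lambda}\mathcal P_a(x-y)\le1+\delta$ for all $y$. Completing the squares around the density $\mathcal P_{a-1}*\rho$, we find
$$\cC[\tilde q;w_1]\ge\tilde q(w_a*\rho)-\tfrac12D_{2a-1}(\rho)\ge\tilde q(w_a*\rho)-\tfrac12D_0(\rho).$$
Put $U=\Phi-gw_a*\rho=\mathcal P_a*u+(\Phi-\mathcal P_a*\Phi)$. By Lemma \ref{minimizer}, $|U|\le5\|\Phi\|_\infty\le\delta$. Using \eqref{occ}, we get
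\begin{equation}\label{lower}
\tilde H-\tilde q(\Phi)\ge\sum_{x,s}\big(|s|-\sgn(s)U(x)\big)\mathsf n_{x,s}-\frac g2D_0(\rho)\ge-\sum_x\mathsf p(U(x))-\frac g2D_0(\rho).
\end{equation}
By Jensen's inequality, $\mathsf A\sum_x|\mathcal P_a*u(x)|^3\le(1+\delta)\|u\|_3^3$. As $|\Phi|\le1$, the sum $\sum_x|\Phi(x)-\Phi(x-y)|^3$ is at most $C_0(\|\Phi\|_3^3+G)$ for every $y$, and at most $C_rG$ if $|y|\le r$. Choose $r$ so that $\mathcal P_a$ has mass at most $\delta^3$ in $\{|y|>r\}$. Then
$$\sum_x|(\Phi-\mathcal P_a*\Phi)(x)|^3\le C_0\delta^3\|\Phi\|_3^3+CG .$$
Minkowski's and Young's inequalities now give $\mathsf A\sum_x|U(x)|^3\le\|u\|_3^3+C_0\delta\|\Phi\|_3^3+CG$. The lower bound follows from \eqref{lower}, \eqref{pressure} and \eqref{dual}.

\smallskip
\noindent\underline{The trial state.} Let $\nu^0_x$ be the integral of $\rho$ over the Voronoi cell of $x$. By Lemma \ref{minimizer} we have $|\nu^0_x|\le C_0\|\Phi\|_\infty^2$. At each site we fill the levels $s$ that have the sign of $\nu_x^0$ and $d_s>0$, in order of increasing $|s|$. This defines numbers $0\le\tau_s(x)\le1$ with
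$$\sum_s\sgn(s)\,d_s\tau_s(x)=\nu_x^0 .$$
By \eqref{dos2} this is possible, and the last level used has modulus $t_x\le\delta$, with $t_x\lesssim|\nu_x^0|^{1/2}+R^{-1}$. (We put $t_x=0$ if $\nu_x^0=0$.) Jensen's inequality gives $\sum_x|\nu^0_x|^{3/2}\le\mathsf A^{1/2}\int|\rho|^{3/2}$. Hence
\begin{equation}\label{levels}
\sum_s|s|^3\|\tau_s\|_1\lesssim\sum_xt_x^3\lesssim\cI .
\end{equation}
The operator $\gamma=\sum_s\theta_s\tau_s\theta_s$ satisfies $0\le\gamma\le1$. Let $\langle\cdot\rangle$ be the gauge invariant quasi--free state of the fields $c$ whose one--particle density matrix is $\gamma$ for each spin. We have $\sum_s|s|d_s\tau_s(x)=t_x|\nu^0_x|-\mathsf p(t_x)$. Inserting \eqref{pressure} and maximizing over $t_x$, we obtain
\begin{equation}\label{kinetic}
\langle H_0\rangle\le(1+\delta)^2\sum_{x,s}|s|d_s\tau_s(x)\le(1+C_0\delta)\frac{2\sqrt\pi}3\int|\rho|^{\frac32}+CR^{-1}.
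\end{equation}

Let $\nu_y=\langle\tilde q_y\rangle$. We regard $\nu$ and $\nu^0$ as measures on $\T$. We have $\tilde q(f)=d\Gamma(\tilde f)$ with $\tilde f=\sum_s\sgn(s)\theta_sf\theta_s$, and the variance of this operator is $2\tr(\gamma\tilde f(1-\gamma)\tilde f)\le2\tr(\gamma\tilde f^2)$. Therefore
\begin{equation}\label{exchange}
\langle\cC[\tilde q;w_1]\rangle-\frac12D_1(\nu)\le\sum_{s,z}\tau_s(z)\sum_{x,y}w_1(x-y)\big(\theta_s\tilde{\mathbf 1}_x\tilde{\mathbf 1}_y\theta_s\big)(z,z)\lesssim\sum_s|s|^3\|\tau_s\|_1\lesssim\cI .
\end{equation}
Indeed, $\theta_s\theta_{s'}$ vanishes unless $s$ and $s'$ are equal or adjacent. So the kernel in \eqref{exchange} is a sum of boundedly many terms $\pm(\theta_s\theta_{s'})(z,x)\,(\theta_{s'}\theta_{s''})(x,y)\,(\theta_{s''}\theta_s)(y,z)$. By Lemma \ref{kernel} and $|w_1(x)|\lesssim(1+|x|)^{-1}$, the sum over $x$ and $y$ is $\lesssim|s|^3$.

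\smallskip
\noindent\underline{The density of the trial state.} Let $T_s(x,y)=2\sum_{s'}|(\theta_s\theta_{s'})(x,y)|^2$. Then $\nu=\sum_s\sgn(s)T_s\tau_s$, $\ \sum_yT_s(x,y)=d_s$, and $T_s(x,y)\lesssim s^4(1+|s||x-y|)^{-4}$. By \eqref{path},
$$(\nu-\nu^0)(f)=\pi(\nabla f),\qquad\pi=\sum_s\pi^s,\qquad\pi^s_b=\sgn(s)\sum_{x,y}\tau_s(x)T_s(x,y)\ell_b(x,y).$$
Schur's test gives $\|\pi^s\|_r\lesssim|s|\,\|\tau_s\|_r$ and $\|T_s\tau_s\|_r\lesssim s^2\|\tau_s\|_r$ for $1\le r\le\infty$. For finite $r$ we have $\|\tau_s\|_r^r\lesssim\min\{|s|^{-3}\cI,R^2\}$ by \eqref{levels}. We use the first bound for the $O(|\log g|)$ levels with $g^N\le|s|\le2$, and the second for the lower ones. This yields
$$\|\pi\|_3\prec\cI^{\frac13},\qquad\|\pi\|_\infty\lesssim1,\qquad\|\nu-\nu^0\|_{3/2}\prec\cI^{\frac23}.$$
By \eqref{short}, \eqref{long} and H\"older's inequality,
\begin{equation}\label{smear}
D_1(\nu-\nu^0)\le\sum_x|\nu_x-\nu_x^0|\,|\pi(\nabla v_x)|+Cg^NR^2\prec\cI,\qquad|(\nu-\nu^0)(\Phi)|\prec\cI^{\frac13}G^{\frac23}.
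\end{equation}
The measure $\nu^0-\rho$ has mass zero on each cell, and $|\rho|\le1$. Lemma \ref{coulomb} $(ii)$ with $a=1$ and Schur's test give the first of the bounds
\begin{equation}\label{cells}
D_1(\nu^0-\rho)\lesssim\int\rho^2\lesssim\cI,\qquad|(\nu^0-\rho)(\Phi)|\lesssim\|\rho\|_3\,G^{\frac23}\lesssim\cI^{\frac13}G^{\frac23},
\end{equation}
and the second follows from H\"older's inequality. Finally,
$$D_1(\nu)\le(1+\delta)D_0(\rho)+CD_1(\nu-\nu^0)+CD_1(\nu^0-\rho),\qquad\cI^{\frac13}G^{\frac23}\le g\,\cI+g^{-\frac12}G .$$
Since $\tilde E(\Phi)\le\langle H_0\rangle+g\langle\cC[\tilde q;w_1]\rangle-\nu(\Phi)$, the upper bound follows from \eqref{kinetic}--\eqref{cells} and Lemma \ref{minimizer}.
\end{proof}

\medskip
\noindent\textbf{\large Proof of Theorem \ref{uniform}.}
\begin{proof}
We use Theorem \ref{dressing} and Proposition \ref{semiclassics} with $N+1$ in place of $N$, and with $\delta$ so small that $C_0\delta\le\ve/2$. If $R<R_0$, the left hand side of the claimed inequality is bounded by a constant, and it is absorbed by $CR^{-1}$.

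Let $R\ge R_0$. Theorem \ref{dressing} gives
$$\pm\Big(\cU^*\big(H-q(\Phi)\big)\cU-e-\tilde H+\tilde q(\Phi)\Big)\le\eta\tilde H+\mathrm{Err},\qquad\eta\prec g,\quad\mathrm{Err}\prec g^{-\frac12}G+g^{N+1}R^2 .$$
For small $g$ we have $\eta\le\frac12$. Since $\tilde H\ge0$ and $\tilde H\Omega=\tilde q(\Phi)\Omega=0$, we have $\tilde E(0)=0$ and $\tilde E(\Phi)\le0$. From the identity
$$(1\pm\eta)\tilde H-\tilde q(\Phi)=(1\pm2\eta)\big(\tilde H-\tilde q(\Phi)\big)\mp\eta\big(\tilde H-\tilde q(2\Phi)\big)$$
we deduce that $|E(\Phi)-e-\tilde E(\Phi)|\le\eta|\tilde E(2\Phi)|+\mathrm{Err}$. In the same way $|E(0)-e|\le\mathrm{Err}$. We now apply Proposition \ref{semiclassics} to $\Phi$ and to $2\Phi$, and note that $|\min\cF_{2\Phi}|\le\frac8{3\pi}\|\Phi\|_3^3$. The result is
$$\big|E(\Phi)-E(0)-\min\cF_\Phi\big|\le\frac\ve2\|\Phi\|_3^3+CR^{-1}+C|\log g|^C\big(g\|\Phi\|_3^3+g^{-\frac12}G+g^{N+1}R^2\big).$$
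This implies the theorem if $g_0$ is small enough.
\end{proof}

\noindent\textbf{\large Proof of Corollary \ref{gap}.}
\begin{proof}
For a constant potential $\mu$ the minimizer of $\cF_\mu$ is constant, and $\min\cF_\mu=-|\mu|^3|\T|/3\pi$. Let $0<t<\frac12$ and apply Theorem \ref{uniform} with the parameters $t^2$ and $3N+1$. For small $g$ and large $R$ we find
$$\frac{E(\mu')-E(0)}{|\T|}=-\frac{|\mu'|^3}{3\pi}+O(t^2|\mu|^3)\qquad\text{for }\mu'\in\{\mu,(1\pm t)\mu\},$$
with an absolute implicit constant. By the variational principle, $E((1\pm t)\mu)\le E(\mu)\mp t\mu\langle\Psi,q(1)\Psi\rangle$. Hence the charge per unit area is $\mu|\mu|/\pi+O(t\mu^2)$. It suffices to take $t$ small.
\end{proof}

\section{Convergence to the Thomas--Fermi minimizer}\label{limit}

It remains to rescale and to pass from the torus to the plane.

\medskip
\noindent\textbf{\large Proof of Theorem \ref{main}.}
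\begin{proof}
$(i)$ We have $k_FZ=k_F^3L^2/\pi$ and $L^{-1}=2gk_F$. The assumptions give $\|\Phi\|_\infty\lesssim k_F\to0$ and
$$\|\Phi\|_3^3\lesssim k_FZ,\qquad G(\Phi)\lesssim(k_F/L)^{\frac32}L^2\lesssim g^{\frac32}k_FZ,\qquad g^{3N}R^2\le R^{-1}=o(k_FZ).$$
Theorem \ref{uniform}, with $3N$ in place of $N$ and arbitrary $\ve$, shows that $E(\Phi)-E(0)=\min\cF_\Phi+o(k_FZ)$. Substituting the density $\frac1\pi k_F^2\rho(x/L)$ in \eqref{FPhi}, we obtain $k_FZ\,\mathcal E_g(\rho)$, where
$$\mathcal E_g(\rho)=\frac23\int_{\T/L}|\rho|^{\frac32}-\int_{\T/L}V_g\rho+\frac12\|\rho\|^2_{\mathring H^{-1/2}(\T/L)} .$$
The zero Fourier mode is omitted from the last norm. We must show that $\min\mathcal E_g\to\min\mathcal E^{TF}_V$.

For $\varphi\in C_c^\infty(\R^2)$ the squared norms of $\varphi$ in $\mathring H^{\pm1/2}(\T/L)$ are Riemann sums. As $R/L\to\infty$ they converge to the squared norms in $\mathring H^{\pm1/2}(\R^2)$. Moreover $C_c^\infty(\R^2)$ is dense in $\mathcal H$. Indeed, a smooth cut--off of $\hat\rho$ to annuli and Bernstein's inequality show that Schwartz functions are dense, and these can be truncated in $L^{4/3}\cap L^{3/2}\subset\mathcal H$. Hence $\limsup\min\mathcal E_g\le\min\mathcal E_V^{TF}$.

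Conversely, the minimizers $\rho_g$ of $\mathcal E_g$ are bounded in $L^{3/2}(\R^2)$, and their Coulomb energies are bounded. Their means $\bar\rho_g$ tend to zero by H\"older's inequality. Along a subsequence which realizes the lower limit of $\min\mathcal E_g$, we may assume $\rho_g\rightharpoonup\rho$ in $L^{3/2}(\R^2)$. Then $\int V_g\rho_g\to\int V\rho$. For every $\varphi\in C_c^\infty(\R^2)$,
$$\frac12\|\rho_g\|^2_{\mathring H^{-1/2}(\T/L)}\ge\int(\rho_g-\bar\rho_g)\varphi-\frac12\|\varphi\|^2_{\mathring H^{1/2}(\T/L)}\longrightarrow\int\rho\varphi-\frac12\|\varphi\|^2_{\mathring H^{1/2}(\R^2)} .$$
Taking the supremum over $\varphi$, we see that $\rho\in\mathcal H$ and $\liminf\min\mathcal E_g\ge\mathcal E^{TF}_V(\rho)$. This proves $(i)$.

$(ii)$ Let $\mathsf e(t)=\min\mathcal E^{TF}_{V+tf}$. As $t\to0$, the functions $\rho_{V+tf}$ form a minimizing family for $\mathcal E_V^{TF}$. By uniqueness they converge weakly to $\rho_V$. Since
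$$-t\int f\rho_{V+tf}\le\mathsf e(t)-\mathsf e(0)\le-t\int f\rho_V,$$
we get $\mathsf e'(0)=-\int f\rho_V$. Put $f_L=f(\cdot/L)$. By the variational principle,
$$E(\Phi+tk_Ff_L)\le E(\Phi)-tk_F\langle\Psi_g,q(f_L)\Psi_g\rangle .$$
Part $(i)$ applies to $V_g+tf$, so that
$$\limsup_{g\to0}\ \frac tZ\,\langle\Psi_g,q(f_L)\Psi_g\rangle\le\mathsf e(0)-\mathsf e(t)\qquad\forall t\in\R .$$
Dividing by $t$ and letting $t\to0^+$ and $t\to0^-$, we obtain $(ii)$.
\end{proof}

\noindent\textbf{\large Proof of Corollary \ref{screening}.}
\begin{proof}
Here $V_g(x)=\frac z{2\pi}Lw_L(Lx)$. By Lemma \ref{coulomb} $(iii)$, this function satisfies the bounds required in Theorem \ref{main}. On the cell, whose area is $O(R^2/L^2)$, it differs from $V(x)=\frac z{2\pi}(1+|x|^2)^{-1/2}$ by $O(L/R)$. Hence $V_g\to V$ in $L^3(\R^2)$. Theorem \ref{main} $(ii)$ and statement $(b)$ of the Introduction give
$$\mathcal Q(r)=\frac1z\int_{\R^2}\Big(1-f\Big(\frac xr\Big)\Big)\rho_V(x)\,dx\simeq\int_r^\infty\frac{dt}{t(\log t)^2}=\frac1{\log r}\qquad\text{as }r\to\infty .$$
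\end{proof}

\appendix
\section{Appendix}

We collect the bounds on the periodic Coulomb kernel \eqref{wa} that were used above.

\begin{lemma}\label{coulomb}
Let $a\ge1$. The following estimates hold with absolute constants, uniformly in $R$ and $z\in\T$:
\begin{itemize}
\item[$(i)$] $\displaystyle\sum_{x\in\Lambda}|(w_1-w_a)(x-z)|\lesssim a$ \ and \ $\displaystyle\sum_{x\in\Lambda}\sup_{|y-x|\le3}|\nabla(w_1-w_a)(y-z)|\lesssim1+\log a$;
\item[$(ii)$] $\displaystyle\sum_{x\in\Lambda}\sup_{|y-x|\le3}|\nabla^2w_a(y-z)|\lesssim a^{-1}$;
\item[$(iii)$] if $a\le R$, then $w_a(x)=(a^2+|x|^2)^{-1/2}+O(R^{-1})$ and $|\nabla w_a(x)|\lesssim(a+|x|)^{-2}$ on the cell of $\T$ centred at the origin.
\end{itemize}
In particular, \eqref{short} and \eqref{long} hold.
\end{lemma}
\begin{proof}
The function $\mathsf W_a(x)=(a^2+|x|^2)^{-1/2}$ has Fourier transform $2\pi e^{-a|p|}/|p|$. For $1\le a\le a'$, Poisson's summation formula gives
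$$(w_a-w_{a'})(x)=\sum_{y\in R\cL}(\mathsf W_a-\mathsf W_{a'})(x+y)-\frac{2\pi(a'-a)}{|\T|},\qquad\nabla^2w_a(x)=\sum_{y\in R\cL}\nabla^2\mathsf W_a(x+y).$$
For $l=0,1$ we have
$$|\nabla^l(\mathsf W_a-\mathsf W_{a'})(x)|\lesssim\min\big\{(a+|x|)^{-1-l},\ a'^2|x|^{-3-l}\big\},\qquad|\nabla^2\mathsf W_a(x)|\lesssim(a+|x|)^{-3}.$$
Summing over the infinite lattice proves $(i)$ and $(ii)$. For $(iii)$ take $a'=R$. The terms with $y\ne0$ contribute $O(R^{-1-l})$, and $|\nabla^lw_R|\lesssim R^{-1-l}$ by \eqref{wa}.

Estimate \eqref{short} is $(i)$ with $a=g^{-N}$. In the situation of \eqref{long} we have $\cC[r;w^>]=\frac12\sum_{b,b'}(\nabla_b\nabla_{b'}w^>)P_bP_{b'}$, where the two differences act on the two variables of $w^>(x-y)$. So \eqref{long} follows from $(ii)$.
\end{proof}

\end{document}
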